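\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[capitalise,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\IMG}{IMG}
\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\rist}{rist}
\DeclareMathOperator{\im}{im}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}

\title[Automorphisms and isomorphisms of branch groups]{Automorphisms and isomorphisms of branch groups generated by bounded automata}
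\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bounded automata generate most of the classical branch groups, among them the first Grigorchuk group and the Gupta--Sidki groups. We prove that every regular branch group generated by a bounded automaton has a locally finite outer automorphism group and a finitely presented abstract commensurator, and that isomorphism and commensurability of such groups are decidable.
\end{abstract}

\maketitle

\section{Introduction}

A finite automaton acting on a regular rooted tree $X^*$ is called \emph{bounded} if its states have a bounded number of non-trivial sections on each layer. This condition was isolated by Sidki~\cite{Sid00}. It covers most of the examples on which the theory of branch groups was built: the first Grigorchuk group~\cite{Gri80}, the Gupta--Sidki groups~\cite{GS83} and all other multi-GGS groups, the Hanoi towers group on three pegs, and the iterated monodromy groups of post-critically finite polynomials, see~\cite{Nek05}.

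We ask which automorphisms such a group can have, and when two such groups are isomorphic. Isomorphisms between weakly branch groups are induced by homeomorphisms of the boundary of the tree, and often by automorphisms of the tree itself, see~\cite{GW03,LN02,Rov02}. Martino~\cite{Mar26} recently showed that the automorphism group of a finitely generated weakly branch group always acts on a refinement of the tree. These theorems do not say which homeomorphisms occur.

That question has been answered for one family at a time, by calculations with the defining recursions. The automorphism group of the Gupta--Sidki $3$-group was found by Sidki~\cite{Sid87}, and that of the first Grigorchuk group by Grigorchuk and Sidki~\cite{GS04}; see also~\cite{BS05}. Petschick~\cite{Pet22} treated the non-constant multi-GGS groups. For all these branch groups the outer automorphism group is locally finite. R\"over~\cite{Rov02} proved that the abstract commensurator of the first Grigorchuk group is finitely presented. Isomorphism classes are likewise known within particular families, e.g.\ \cite{Nek07,Pet19}. The algorithmic isomorphism problem for automaton groups is raised in~\cite{GNS00}; for unrestricted automata even the conjugacy problem is unsolvable~\cite{SV12}.

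Our main result applies to all regular branch groups generated by bounded automata.

\begin{theorem}\label{thm:main}
The following statements hold.
\begin{enumerate}
\item The outer automorphism group of a regular branch group generated by a bounded automaton is locally finite.
\item The abstract commensurator of such a group is finitely presented.
\item There is an algorithm that, given two bounded automata generating regular branch groups, decides whether the groups are isomorphic, and whether they are abstractly commensurable.
\end{enumerate}
\end{theorem}

The two alphabets in (3) may differ. We do not assume that the groups are periodic, just-infinite or self-replicating, nor that isomorphisms respect the trees. All three statements rest on one finiteness theorem, which also covers weakly branch groups such as the Basilica group. Call a group \emph{admissible} if it is generated by a bounded automaton and is either regular branch, or self-replicating and weakly regular branch. These terms, and the sections $\varphi|_v$ of a homeomorphism $\varphi$, are defined in \cref{sec:prelim}.

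\begin{theorem}\label{thm:finite}
Let $G \leq \Aut(X^*)$ and $H \leq \Aut(Y^*)$ be admissible. There is a finite set $\cF$ of maps $X^\omega \to Y^\omega$ with the following property. Every isomorphism between finite-index subgroups of $G$ and $H$ is induced by a homeomorphism $\varphi\colon X^\omega \to Y^\omega$ such that $\varphi|_v \in \cF$ for all but finitely many $v \in X^*$.
\end{theorem}

Thus each such isomorphism is computed by a finite transducer, and the recurrent states of all these transducers come from a single finite set. We obtain several further consequences.

\begin{corollary}\label{cor:main}
Let $G \leq \Aut(X^*)$ and $H \leq \Aut(Y^*)$ be admissible.
\begin{enumerate}
\item A finite-index subgroup of $\Aut(G)$ is contained in $\bigcup_{n} G \wr \Sym(X^n)$.
\item The group $\Aut(G)$ is amenable. It is periodic if $G$ is periodic.
\item If $G$ and $H$ are abstractly commensurable, then $|X|^a = |Y|^b$ for some positive integers $a$ and $b$.
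\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:quadratic}
Two complex quadratic polynomials with periodic critical point have isomorphic iterated monodromy groups if and only if they have the same kneading sequence.
\end{corollary}

The `if' part of \cref{cor:quadratic} is due to Bartholdi and Nekrashevych~\cite{BN08}. We prove the converse in \cref{sec:examples}. There we also show that `bounded' cannot be weakened to `contracting' in \cref{thm:main}~(1): the outer automorphism group of a contracting regular branch group may contain $\GL_n(\Z)$.

The idea of studying an isomorphism through its sections goes back to~\cite{Sid87}, and is used in~\cite{Nek07,Pet19,Pet22}. Finite-state conjugators between given bounded automorphisms of a tree are studied in~\cite{BBSZ13}. Our contribution is a bound that does not depend on the isomorphism, and that holds without a common invariant tree. It exploits the bounded boundary of the tiles of the Schreier graphs, cf.~\cite{BN03}. To pass from \cref{thm:finite} to \cref{thm:main}~(2) we apply a theorem of Belk, Bleak, Matucci and Zaremsky~\cite{BBMZ}.

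\section{Groups generated by bounded automata}\label{sec:prelim}

\subsection{Regular rooted trees and maps between their boundaries}
Let $X$ and $Y$ be finite alphabets with at least two letters. The free monoid $X^*$ is a rooted tree with layers $X^n$. Its boundary $X^\omega$ carries the product topology and the uniform probability measure $\mu$. The sets $vX^\omega$, for $v \in X^*$, are called \emph{cones}. Maps act from the right, and $g^\varphi = \varphi^{-1}g\varphi$.

Let $\varphi\colon X^\omega \to Y^\omega$ be continuous and injective. For $v \in X^*$ we write $v^\varphi$ for the longest common prefix of the points of $(vX^\omega)^\varphi$. The \emph{section} $\varphi|_v \colon X^\omega \to Y^\omega$ is defined by
\[
(v\xi)^\varphi = v^\varphi\, \xi^{\varphi|_v}.
\]
For automorphisms of the tree these are the usual notions. We have $\varphi|_{vw} = (\varphi|_v)|_w$ and, for $g \in \Aut(X^*)$ and $h \in \Aut(Y^*)$,
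\begin{equation}\label{eq:chain}
(g\varphi)|_v = g|_v\,\varphi|_{v^g}, \qquad (\varphi h)|_v = \varphi|_v\, h|_{v^\varphi}.
\end{equation}
The map $\varphi$ is \emph{rational} if it has only finitely many distinct sections.

For $\theta \in \Homeo(X^\omega)$, let $v*\theta$ be the homeomorphism that sends $v\xi$ to $v\xi^\theta$ and is trivial outside $vX^\omega$. For $U \leq \Aut(X^*)$ we put
\[
U^{X^n} = \prod_{v \in X^n} v*U \quad\text{and}\quad U_v = \{ g|_v \mid g \in \stab_U(v) \}.
\]
The group of elements of $U$ supported in $B \subseteq X^\omega$ is denoted $\rist_U(B)$. A \emph{block} of $U$ is a closed set $B$ such that every $B^g$ with $g \in U$ is equal to $B$ or disjoint from it.

The orbit closures of $U$ partition $X^\omega$. There is only one if and only if $U$ is \emph{spherically transitive}, i.e.\ transitive on every layer. In that case $\mu$ is the only $U$-invariant probability measure. If $U$ has index at most $c$ in a spherically transitive group, then every orbit closure of $U$ has measure at least $1/c$. Hence there are finitely many of them, and they are open.

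\subsection{Bounded automata and branch groups}
A \emph{bounded automaton} is a finite set $S \subseteq \Aut(X^*)$, closed under taking sections, for which there is an integer $C \geq 1$ with
\begin{equation}\label{eq:bounded}
|\{ (v,s) \in X^n \times S \mid s|_v \neq 1 \}| \leq C \quad\text{for all } n.
\end{equation}
The group $G = \langle S \rangle$ is closed under taking sections, and each of its elements has a bounded number of non-trivial sections on each layer. We call $G$ \emph{self-replicating} if $G_v = G$ for all $v$.

A spherically transitive group $G$ is \emph{weakly regular branch} over a non-trivial normal subgroup $K$ if $K^X \leq K$. It is \emph{regular branch} if moreover $K$ has finite index. In the latter case normality is no restriction, since $K$ may be replaced by its normal core. As $K \leq G_v$, the indices $|G:G_v|$ are bounded for every admissible group~$G$.

We need the following results from the literature; see \cite{BN03} or \cite[Section~3.9]{Nek05} for (1), \cite{BKN10} for (2), \cite{Rub89} or \cite{BEM} for (3), and \cite{BBMZ} for (4).

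\begin{theorem}\label{thm:facts}
The following statements hold.
\begin{enumerate}
\item A group $G$ generated by a bounded automaton is contracting: there is a finite set $\mathcal N \subseteq G$ such that every $g \in G$ satisfies $g|_v \in \mathcal N$ for all sufficiently long $v$.
\item A group generated by a bounded automaton is amenable.
\item Call a group of homeomorphisms of a Cantor space locally dense if, for every open set $O$ and every $\xi \in O$, the orbit of $\xi$ under the elements supported in $O$ is dense in a neighbourhood of $\xi$. Every isomorphism between locally dense groups is induced by a homeomorphism.
\item Let $\Gamma$ be a group of rational homeomorphisms of $X^\omega$. Suppose that $\Gamma$ contains the Higman--Thompson group of piecewise prefix replacements, as well as every homeomorphism that agrees locally with elements of $\Gamma$. Suppose also that there is a finite set containing $\varphi|_v$ for every $\varphi \in \Gamma$ and all but finitely many $v$. Then $\Gamma$ is finitely presented.
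\end{enumerate}
\end{theorem}

Statement (4) is the case of the full shift in the theorem that full contracting rational similarity groups are finitely presented.

From now on, $G = \langle S \rangle \leq \Aut(X^*)$ and $H = \langle T \rangle \leq \Aut(Y^*)$ are admissible groups, weakly regular branch over $K$ and $L$, respectively. If the groups are regular branch, we take $K$ and $L$ of finite index. We enlarge the bounded automata $S$ and $T$ so that they are closed under inversion, contain $1$, and contain a set $\mathcal N$ as in \cref{thm:facts}~(1). Their constants in \eqref{eq:bounded} are denoted $C_G$ and $C_H$.

\subsection{Subgroups of finite index}
The derived subgroup $M = K'$ is normal in $G$ and satisfies $M^X \leq M$. It is non-trivial, since an element $g \in K$ that moves $v$ does not commute with $v*g$. It may have infinite index, but this is no longer so after taking sections.

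\begin{lemma}\label{lem:derived}
There is an integer $\ell$ such that $|G_u : M_u| \leq |X|^\ell$ for all $u \in X^\ell$.
\end{lemma}

\begin{proof}
Let $1 \neq m \in M$. It moves some vertex, and hence all descendants of that vertex. Since $m$ has boundedly many non-trivial sections on each layer, there is a word $p$ with $q = p^m \neq p$ and $m|_p = 1$. Put $C = C_G$ and $\ell = C|p|$. As $M$ is normal and $G$ is transitive on $X^\ell$, it is enough to consider the word $u = pp\cdots p$ of length $\ell$.

Let $G$ act on $X^\ell \times G$ by $(v,f)^g = (v^g, f\,g|_v)$. Let $\Omega$ be the orbit of $(u,1)$, and put $\Theta = X^\ell \times \{1\}$. By \eqref{eq:bounded}, there are at most $C$ pairs $(z,s) \in \Theta \times S$ with $z^s \notin \Theta$. Using elements $w*m \in M$, we can replace the factors $p$ of $u$ by $q$, one at a time and with trivial section. Hence the $M$-orbit $O_0$ of $(u,1)$ contains $2^C$ distinct points $z_i$ of $\Theta$.

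The group $G$ permutes the $M$-orbits in $\Omega$ transitively. Given such an orbit $O$, choose a shortest word $s_1 \cdots s_n$ over $S$ that maps $O_0$ to $O$, and consider the $2^C$ paths
\[
z_i,\quad z_i^{s_1},\quad \dots,\quad z_i^{s_1 \cdots s_n}.
\]
They are pairwise disjoint. Indeed, points visited at the same time are distinct, and points visited at different times lie in different $M$-orbits, by the minimality of $n$. As $2^C > C$, one of the paths stays in $\Theta$. So $O$ meets $\Theta$, and $\Omega$ consists of at most $|X|^\ell$ orbits of $M$.

Finally, $(u,f) \in \Omega$ for all $f \in G_u$, and two such points $(u,f)$ and $(u,f')$ lie in the same $M$-orbit if and only if $fM_u = f'M_u$.
\end{proof}

Fix such an $\ell$. Put $c_G = |G:K|\,|X|^\ell$ if $G$ is regular branch, and $c_G = |X|^\ell$ otherwise, so that $|G:M_u| \leq c_G$ for all $u \in X^\ell$. Put $\delta_G = |X|^{-\ell-1}/c_G$. The constants $c_H$ and $\delta_H$ are defined in the same way.

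\begin{lemma}\label{lem:finite index}
Let $U \leq G$ have finite index. There is an integer $k$ with $M^{X^k} \leq U$, and for any such $k$ the following statements hold.
\begin{enumerate}
\item For all sufficiently long $v$, the group $U_v$ is spherically transitive and has index at most $c_G$ in $G$.
\item Let $B$ be a block of $U$ with more than one point, and let $w$ be the longest common prefix of its points. If $|w| \geq k$, then $\mu(B) \geq \delta_G\, \mu(wX^\omega)$.
\item The group $U$ is locally dense. The centralisers in $\Homeo(X^\omega)$ of $U$, and of $U_v$ for $|v| \geq k$, are trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Some element $g$ of the normal core of $U$ moves a vertex $v$. For $a,b \in v*K$ we have $[[a,g],b] = [a^{-1},b]$. So the core contains $v*M$, and hence $M^{X^{k}}$ for $k = |v|$.

If $|v_0| \geq k$ and $|u| = \ell$, then $U_{v_0u} \geq M_u$. Moreover, a sufficiently small cone $vX^\omega$ lies in a single orbit closure of $U$, and then $U_v$ is spherically transitive. This proves (1).

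By \cref{lem:derived}, every orbit closure of $M$ has measure at least $|X|^{-\ell}/c_G$; in particular, these closures are open. In (2), the block $B$ meets two distinct cones $wxX^\omega$ and $wx'X^\omega$ with $x,x' \in X$. The subgroup $wx*M$ of $U$ fixes a point of $B$, so it preserves $B$. Thus $B$ contains one of its orbit closures in $wxX^\omega$, and (2) follows.

The subgroups $w*M$ with $|w| \geq k$ show that $U$ is locally dense. A non-trivial homeomorphism moves arbitrarily small cones $wX^\omega$ off themselves, and then does not centralise $w*M$. Since $U_v \geq M$ for $|v| \geq k$, this proves (3).
\end{proof}

\begin{definition}
A homeomorphism $\varphi \colon X^\omega \to Y^\omega$ is a \emph{commensuration} from $G$ to $H$ if $U^\varphi = W$ for some finite-index subgroups $U \leq G$ and $W \leq H$. It is a \emph{conjugacy} if $G^\varphi = H$.
\end{definition}

By \cref{thm:facts}~(3) and \cref{lem:finite index}~(3), every isomorphism between finite-index subgroups of $G$ and $H$ is induced by a unique commensuration. In particular, we may identify $\Aut(G)$ with the normaliser of $G$ in $\Homeo(X^\omega)$, and the abstract commensurator $\Comm(G)$ with the group of commensurations from $G$ to itself.

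\subsection{Strategy for the proof of \cref{thm:main}}
A commensuration $\varphi$ labels each edge of a Schreier graph of $U$ by a pair of sections, one in $G$ and one in $H$. The labels of the closed paths at $v$ form a subgroup of $G \times H$, which determines $\varphi|_v$ up to boundedly many choices. The number of edges with a non-trivial label depends on $\varphi$. However, these edges lie in clusters whose number does not depend on $\varphi$, and on a deep layer a short path through a cluster has its label in $S \times T$. Hence only finitely many subgroups occur, which proves \cref{thm:finite}.

The structure of $\Aut(G)$ and $\Comm(G)$ follows quickly. For the isomorphism problem we must also control the layers near the root. We do this by a pumping argument.

\section{The sections of a commensuration}

Let $\varphi$ be a commensuration from $G$ to $H$, with $U^\varphi = W$. The map $v \mapsto v^\varphi$ satisfies $(v^g)^\varphi = (v^\varphi)^{g^\varphi}$ for $g \in U$. For $v \in X^*$ and $g \in U$ put
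\[
\gamma(v,g) = \bigl(g|_v,\ g^\varphi|_{v^\varphi}\bigr) \in G \times H.
\]
Then $\gamma(v,gg') = \gamma(v,g)\gamma(v^g,g')$. Applying \eqref{eq:chain} to $g\varphi = \varphi g^\varphi$ gives
\begin{equation}\label{eq:transport}
\varphi|_{v^g} = (g|_v)^{-1}\, \varphi|_v\; g^\varphi|_{v^\varphi}.
\end{equation}
The set $\Delta_v = \gamma(v, \stab_U(v))$ is a subgroup of $G \times H$ with first projection $U_v$, and
\begin{equation}\label{eq:intertwine}
g\,\varphi|_v = \varphi|_v\, h \quad\text{for all } (g,h) \in \Delta_v.
\end{equation}

\begin{lemma}\label{lem:fibres}
Suppose that $(L')^{Y^k} \leq W$, and let $v \in X^*$ be such that $w = v^\varphi$ has length at least $k$. Then the following statements hold.
\begin{enumerate}
\item The image of $\varphi|_v$ has measure at least $\delta_H$.
\item At most $1/\delta_H$ vertices $u$ in the $U$-orbit of $v$ satisfy $u^\varphi = w$.
\item The second projection of $\Delta_v$ has index at most $1/\delta_H$ in $W_w$.
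\end{enumerate}
\end{lemma}

\begin{proof}
The set $(vX^\omega)^\varphi$ is a block of $W$, so (1) follows from \cref{lem:finite index}~(2). The cones at the vertices $u$ in (2) have disjoint images in $wY^\omega$, each of relative measure at least $\delta_H$. This gives (2). The number of these vertices is the index of $\stab_U(v)^\varphi$ in $\stab_W(w)$, which gives (3).
\end{proof}

The next lemma provides the clusters. For an orbit closure $Z$ of $U$, let $Z_n$ be the set of $v \in X^n$ with $vX^\omega \subseteq Z$. For large $n$, this is a single $U$-orbit and its cones cover $Z$.

\begin{lemma}\label{lem:clusters}
Let $U \leq G$ have finite index, let $Z$ be an orbit closure of $U$, and let $A \subseteq U$ be finite. There is a finite set $E \subseteq U$ and, for every large $n$, a set $P_n \subseteq Z_n$ of size at most $C_Gc_G$ with the following property. If $v \in Z_n$ and $a|_v \neq 1$ for some $a \in A$, then $v^e \in P_n$ for some $e \in E$.
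\end{lemma}

\begin{proof}
Fix $k$ so large that the cones of $Z_k$ cover $Z$ and that $|G:U_{v_0}| \leq c_G$ for some $v_0 \in Z_k$. Choose $R \subseteq G$ with $G = RU_{v_0}$ and $|R| \leq c_G$. Call a vertex $u$ \emph{active} if $s|_u \neq 1$ for some $s \in S$. For $n \geq k$, let $P_n$ be the set of words $v_0q^\rho$, where $\rho \in R$ and $q$ is the suffix of length $n-k$ of an active vertex of $X^n$. Then $P_n \subseteq Z_n$ and $|P_n| \leq C_Gc_G$.

Write each element of $A$ as a word over $S$. If $v \in Z_n$ and $a|_v \neq 1$, then $v^g$ is active for some prefix $g$ of the word for $a$. Write $v = v_1v_2$ with $v_1 \in Z_k$. The suffix of $v^g$ of length $n-k$ is $q = v_2^{g|_{v_1}}$. Choose $t \in U$ with $v_1^t = v_0$. Then
\[
v^t = v_0\, q^f, \quad\text{where } f = (g|_{v_1})^{-1}\, t|_{v_1}.
\]
Write $f = \rho \cdot t'|_{v_0}$ with $\rho \in R$ and $t' \in \stab_U(v_0)$. The element $e = t\,t'^{-1} \in U$ maps $v$ to $v_0q^\rho \in P_n$. It can be chosen to depend only on $g$ and $v_1$, and these range over finite sets independent of $n$.
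\end{proof}

\begin{lemma}\label{lem:intertwiners}
Let $\Delta \leq G \times H$ be a subgroup whose first projection is spherically transitive and has trivial centraliser in $\Homeo(X^\omega)$. Then there are at most $1/\delta_H$ continuous injections $\psi \colon X^\omega \to Y^\omega$ with $\mu(\im \psi) \geq \delta_H$ and $g\psi = \psi h$ for all $(g,h) \in \Delta$.
\end{lemma}

\begin{proof}
The image of such a map is an orbit closure of the second projection of $\Delta$. So the images of two such maps $\psi$ and $\psi'$ are equal or disjoint. If they are equal, then $\psi'\psi^{-1}$ centralises the first projection, whence $\psi = \psi'$.
\end{proof}

We now prove \cref{thm:finite}, in the quantitative form needed later. Let $\cF$ be the set of all maps $\psi$ for which there is a commensuration $\varphi$ from $G$ to $H$ with $\varphi|_v = \psi$ for infinitely many $v$. This set is closed under taking sections.

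\begin{proposition}\label{prop:finite}
There is an integer $r$, computable from $|X|$, $|Y|$, $|S|$, $|T|$, $C_G$, $C_H$, $c_G$, $c_H$ and $\delta_H$, such that the following statements hold.
\begin{enumerate}
\item We have $|\cF| \leq r$, and every commensuration $\varphi$ satisfies $\varphi|_v \in \cF$ for all but finitely many $v$.
\item For every $\psi \in \cF$ there are subgroups $U_\psi \leq G$ and $W_\psi \leq H$ of index at most $r$ such that $W_\psi$ preserves $\im\psi$, and $\psi$ conjugates $U_\psi$ onto the group induced by $W_\psi$ on $\im \psi$.
\item For $\psi \in \cF$ and $u \in X^*$, the set $(uX^\omega)^\psi$ has measure $|X|^{-|u|}\mu(\im\psi)$. For $x \in X$, the word $x^\psi$ has length at most $r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $D = S \times T \subseteq G \times H$, and write $D^j$ for the set of products of $j$ elements of $D$. Put $b = 1 + C_Gc_G + C_Hc_H/\delta_H$. Neither $D$ nor $b$ depends on a commensuration.

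Let $U^\varphi = W$ be as above, let $A$ be a finite symmetric generating set of $U$, and let $Z$ be an orbit closure of $U$. Then $Z^\varphi$ is an orbit closure of $W$. For large $n$, all words $v^\varphi$ with $v \in Z_n$ have the same length $m(n)$, and $m(n) \to \infty$ by continuity.

Apply \cref{lem:clusters} to $(U,Z,A)$ on the layer $n$, and to $(W,Z^\varphi,A^\varphi)$ on the layer $m(n)$. Pull back the second set of vertices along $v \mapsto v^\varphi$, using \cref{lem:fibres}~(2), and the second finite set of elements along $U \cong W$. We obtain a finite symmetric set $E \subseteq U$ and, for every large $n$, a non-empty set $P \subseteq Z_n$ with $|P| \leq b$, such that
\begin{equation}\label{eq:near}
v \in Z_n,\ a \in A,\ \gamma(v,a) \neq 1 \quad\Longrightarrow\quad v^e \in P \text{ for some } e \in E.
\end{equation}
The set $A \cup E$ is finite and independent of $n$. As $G$ and $H$ are contracting, for large $n$ we also have
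\begin{equation}\label{eq:short}
\gamma(v,g) \in D \quad\text{for all } v \in Z_n \text{ and } g \in A \cup E.
\end{equation}

Fix such an $n$. Define a labelled graph with vertex set $P$. It has an edge from $p$ to $p'$ with label $z$ whenever $z \in D^3$ and some $g \in U$ satisfies $p^g = p'$ and $\gamma(p,g) = z$. Every edge has a reverse edge with the inverse label. The label of any path from $p$ to $p'$, i.e.\ the product of its edge labels, is of the form $\gamma(p,g)$ with $p^g = p'$.

Fix $p \in P$. We claim that for every $g \in U$ there are $p' \in P$, $g' \in U$ and a path from $p$ to $p'$, with label $z$, such that
\begin{equation}\label{eq:claim}
p'^{\,g'} = p^g, \qquad \gamma(p',g') \in D^2, \qquad \gamma(p,g) = z\,\gamma(p',g').
\end{equation}
This is clear for $g = 1$. Suppose it holds for $g$, put $v = p^g$, and let $a \in A$. If $\gamma(v,a) = 1$, it holds for $ga$ with $g'a$ in place of $g'$. Otherwise \eqref{eq:near} provides $e \in E$ with $v^e \in P$. By \eqref{eq:short} we may extend the path by an edge from $p'$ to $v^e$ with label $\gamma(p',g'e) \in D^3$. Then \eqref{eq:claim} holds for $ga$ with $(v^e, e^{-1}a)$ in place of $(p',g')$. This proves the claim.

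If $p^g \in P$, the factor $\gamma(p',g')$ in \eqref{eq:claim} is itself the label of an edge from $p'$ to $p^g$. Hence the graph is connected, and $\Delta_p$ is the set of labels of closed paths at $p$. Choosing a spanning tree, we draw two conclusions.
\begin{enumerate}
\item[(a)] The group $\Delta_p$ is generated by a subset of $D^{6b}$.
\item[(b)] Every $v \in Z_n$ is of the form $p^g$ with $g \in U$ and $\gamma(p,g) \in D^{3b}$.
\end{enumerate}

By (a), the group $\Delta_p$ belongs to a fixed list of at most $2^{|D|^{6b}}$ subgroups. For large $n$, \cref{lem:finite index,lem:fibres} and \eqref{eq:intertwine} show that \cref{lem:intertwiners} applies to $\Delta_p$ and $\varphi|_p$. By (b) and \eqref{eq:transport}, all $\varphi|_v$ with $v \in Z_n$ therefore lie in a set of size at most
\[
\delta_H^{-1}\, |D|^{3b}\, 2^{|D|^{6b}}
\]
that is independent of $\varphi$, $Z$ and $n$. Since $U$ has finitely many orbit closures, (1) follows.

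Let $\psi \in \cF$, say $\psi = \varphi|_v$ with $v$ as long as we please. Take for $U_\psi$ and $W_\psi$ the two projections of $\Delta_v$. Their indices are at most $c_G$ and $c_H/\delta_H$, by \cref{lem:finite index}~(1) and \cref{lem:fibres}~(3). So (2) follows from \eqref{eq:intertwine}. Since $U_\psi$ is spherically transitive, $W_\psi$ permutes the sets $(uX^\omega)^\psi$ with $u$ in a given layer transitively. Hence they have the same measure. In particular $|Y|^{-|x^\psi|} \geq \delta_H/|X|$ for $x \in X$, and (3) follows.
\end{proof}

\section{The normaliser and the commensurator}

Let $G \wr \Sym(X^n)$ be the group of homeomorphisms $v\xi \mapsto v^\pi\xi^{g_v}$, where $v \in X^n$, $\pi \in \Sym(X^n)$ and $g_v \in G$. These groups form an ascending chain starting at $G$. Write $G^{[\infty]}$ for their union.

\begin{proposition}\label{prop:virtually inner}
Let $G$ be admissible, and let $\cF$ be the set of \cref{prop:finite} for $H = G$. Then $\Aut(G) \cap G^{[\infty]}$ has index at most $|\cF|$ in $\Aut(G)$.
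\end{proposition}

\begin{proof}
Consider $|\cF|+1$ elements of $\Aut(G)$. At a sufficiently long word $v$, two of them, $\varphi$ and $\varphi'$, have the same section. Both preserve $\mu$, so $|v^\varphi| = |v^{\varphi'}|$. On the open set $(vX^\omega)^\varphi$, the element $\theta = \varphi^{-1}\varphi'$ replaces the prefix $v^\varphi$ by $v^{\varphi'}$. Hence there are $n$ and $w,w' \in X^n$ with $(w\xi)^\theta = w'\xi$ for all $\xi$.

Given $u \in X^n$, choose $g \in G$ with $u^g = w$. Since $\theta = g\,\theta\,(g^\theta)^{-1}$ and $g^\theta \in G$, the map $\theta$ sends $u\xi$ to $u'\xi^f$ for some $u' \in X^n$ and $f \in G$. Thus $\theta \in G \wr \Sym(X^n)$, and $\varphi$ and $\varphi'$ lie in the same coset.
\end{proof}

\begin{proof}[Proof of \cref{cor:main}]
Statement (1) is \cref{prop:virtually inner}. The group $G^{[\infty]}$ is amenable by \cref{thm:facts}~(2), and it is periodic if $G$ is. This gives (2).

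In (3), the finite set $\cF$ is non-empty and closed under taking sections. So $\psi|_u = \psi$ for some $\psi \in \cF$ and some non-empty word $u$. Then $(uX^\omega)^\psi$ has measure $|Y|^{-|u^\psi|}\mu(\im\psi)$, and \cref{prop:finite}~(3) yields $|X|^{|u|} = |Y|^{|u^\psi|}$.
\end{proof}

\begin{proposition}\label{prop:out comm}
Let $G$ be a regular branch group generated by a bounded automaton. Then $\Out(G)$ is locally finite and $\Comm(G)$ is finitely presented.
\end{proposition}

\begin{proof}
Let $\Gamma$ be a finitely generated group with $G \leq \Gamma \leq \Aut(G)$. By \cref{prop:virtually inner}, the subgroup $\Gamma \cap G^{[\infty]}$ has finite index in $\Gamma$. It is therefore finitely generated, and lies in some $G \wr \Sym(X^n)$. The subgroup $K^{X^n} \leq G$ has finite index in this wreath product. So $\Gamma/G$ is finite.

For the second statement we check the hypotheses of \cref{thm:facts}~(4). Rationality and the condition on sections are given by \cref{thm:finite}. For every finite partition of $X^\omega$ into clopen sets $B_i$, the product of the groups $\rist_G(B_i)$ contains some $K^{X^n}$, so it has finite index in $G$. Hence a homeomorphism $\varphi$ is a commensuration as soon as, for each $i$, the groups $\rist_G(B_i)^\varphi$ and $\rist_G(B_i^\varphi)$ share a subgroup of finite index.

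This condition holds if $\varphi$ agrees on $B_i$ with a commensuration. It also holds if $B_i = vX^\omega$ and $\varphi$ replaces the prefix $v$ by $w$, since $(v*K)^\varphi = w*K$. So $\Comm(G)$ contains the Higman--Thompson group and every homeomorphism that agrees locally with commensurations.
\end{proof}

\section{Deciding isomorphism and commensurability}

In this section $G$ and $H$ are regular branch, and only the two automata are given.

A rational map is described by a finite transducer whose states are its sections. In state $\psi$ it reads a letter $x$, writes $x^\psi$ and passes to $\psi|_x$. Transducers can be composed, minimised and tested for equality effectively, see \cite[Section~2]{GNS00}. The image of a cone under a transducer is a closed set recognised by a finite automaton. So one can decide whether it is open, whether it is the whole boundary, and whether two such images are disjoint. Applying the last test to the cones $xX^\omega$ in every reachable state decides injectivity. The inverse of a rational homeomorphism between clopen sets is rational, see \cite{GNS00,BBMZ}, and can hence be found by enumeration.

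We first recover the branch structure from the automaton. The argument uses the finitely presented cover of a contracting group, cf.\ \cite[Section~2.13]{Nek05}, and a finite description of the branching like that of~\cite{Bar}.

\begin{lemma}\label{lem:effective}
From a bounded automaton generating a regular branch group $G$, one can compute a homomorphism from $G$ to a finite group whose kernel $K$ satisfies $K^X \leq K$, as well as the constants $C_G$, $c_G$ and $\delta_G$. One can decide whether a given rational homeomorphism of $X^\omega$ belongs to $G$.
\end{lemma}

\begin{proof}
The enlarged automaton $S$ is found by enumeration. It suffices that, on some layer, all sections of products of two elements of $S$ lie in $S$, and this can be checked. For each $n$, consider the vector that counts, for each $s \in S$, the non-trivial sections of $s$ on $X^n$. These integer vectors are bounded and each determines the next. So we find $C_G$ by computing them until one repeats.

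A word $w$ over $S$ has formal sections $w|_v$, which are words of the same length. Enumerate the maps $\pi$ from $S$ to finite groups $Q$, extended multiplicatively to words, that satisfy the following conditions.
\begin{enumerate}
\item[(a)] If $w$ has length at most $3$ and is trivial in $G$, then $\pi(w) = 1$.
\item[(b)] If $w$ acts trivially on $X$ and $\pi(w|_x) = 1$ for all $x \in X$, then $\pi(w) = 1$.
\end{enumerate}
Both are decidable; (b) is a condition on the subgroup of $(Q \wr \Sym(X)) \times Q$ generated by the images of $S$.

Such a map $\pi$ defines a homomorphism on $G$. To see this, let $w$ be a word that is trivial in $G$. We show by induction on its length that $\pi(w|_v) = 1$ for all long $v$. For length at most $3$ this is (a). In general, on a deep layer the first two letters of each $w|_v$ multiply to an element of $S$. Replacing them by this element shortens the word, and by (a) it does not change the value of $\pi$ on any further section. This completes the induction. Applying (b) layer by layer now gives $\pi(w) = 1$.

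For all these maps in parallel, compute generators $g$ of $K = \ker\pi$ and search for words over $S$ that represent the elements $x*g$, for $x \in X$. If the search succeeds, then $K^X \leq G$, and (b) gives $K^X \leq K$. It succeeds for some $\pi$ because $G$ is regular branch. We can then find the element $m$ and the word $p$ from the proof of \cref{lem:derived}, and so compute $c_G$ and $\delta_G$.

Finally, let $\theta$ be a rational homeomorphism with $n$ distinct sections. Each of its sections on $X^n$ occurs infinitely often. So $\theta$ can lie in $G$ only if it is an automorphism of the tree whose sections on $X^n$ lie in $S$. In that case $\theta \in G \wr \Sym(X^n)$. As $K^{X^n} \leq G$, membership in $G$ can be tested in the finite group $(G/K) \wr \Sym(X^n)$.
\end{proof}

We can now compute the integer $r$ of \cref{prop:finite}. Let $\mathcal C$ be the set of injective maps $X^\omega \to Y^\omega$ with open image that are given by transducers with at most $r$ states, writing at most $r$ letters in each step. This is a computable finite set, and it contains $\cF$.

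Fix a letter $x \in X$ and put $v_n = xx\cdots x \in X^n$. The \emph{depth} of a conjugacy $\varphi$ is the least $n$ with $\varphi|_{v_n} \in \cF$.

\begin{lemma}\label{lem:pumping}
There is a computable integer $\tau$ such that, if $G \cong H$, some conjugacy from $G$ to $H$ has depth less than $\tau$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a conjugacy of minimal depth $d$. Put $\psi_n = \varphi|_{v_n}$ and $B_n = \im\psi_n$, and let $H_n$ be the second projection of $\Delta_{v_n}$. \cref{lem:fibres} applies with $k = 0$, so $|H:H_n| \leq |H:L|/\delta_H$ for all $n$. Since $G_{v_n}$ is spherically transitive, $B_n$ is an orbit closure of $H_n$. The map $\psi_n$ conjugates $G_{v_n}$ onto the group $J_n$ induced by $H_n$ on $B_n$.

For a finitely generated group $\Gamma$, let $\Gamma^\circ$ be the intersection of its subgroups of index at most $|G:K|$. Define the \emph{type} of $n$ to consist of $G_{v_n}$, $H_n$, $B_n$ and the isomorphism
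\[
G_{v_n}/G_{v_n}^\circ \longrightarrow J_n/J_n^\circ
\]
induced by $\psi_n$. A group with $s$ generators has at most $j\,(j!)^s$ subgroups of index at most $j$, and each of them is generated by $sj$ elements. This bounds the number of possible groups $G_{v_n}$ and $H_n$, as well as the order of $G_{v_n}/G_{v_n}^\circ$. The group $H_n$ has at most $|H:H_n|$ orbit closures. So there is a computable bound $\tau$ on the number of types.

Suppose that $d \geq \tau$. Then two integers $0 \leq i < j \leq d$ have the same type. The homeomorphism $\alpha = \psi_j\psi_i^{-1}$ of $X^\omega$ normalises $G_{v_i}$ and acts trivially on $G_{v_i}/G_{v_i}^\circ$. As $G_{v_i}^\circ \leq K$, we obtain
\begin{equation}\label{eq:alpha}
f^{\alpha^{\pm1}} \in fK \quad\text{for all } f \in G_{v_i}.
\end{equation}
For $v \in X^i$ choose $t_v \in G$ mapping $v_i$ to $v$, with $t_{v_i} = 1$. Put $g_v = t_v|_{v_i}$ and
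\[
\theta = \prod_{v \in X^i} v * (g_v^{-1}\alpha\, g_v).
\]

Let $g \in G$, $v \in X^i$ and $u = v^g$. Since $t_v\,g\,t_u^{-1}$ fixes $v_i$, we have $g|_v = g_v^{-1}fg_u$ for some $f \in G_{v_i}$. The conjugate $g^\theta$ maps $vX^\omega$ onto $uX^\omega$ with section $g_v^{-1}f^\alpha g_u$. By \eqref{eq:alpha}, this section lies in $g|_vK$. Hence $g^\theta \in gK^{X^i} \subseteq G$. The same holds for $\theta^{-1}$, so $\theta$ normalises $G$.

Consequently $\theta\varphi$ is a conjugacy from $G$ to $H$. Its section at $v_i$ is $\alpha\psi_i = \psi_j$, so its section at $v_{i+d-j}$ is $\psi_d \in \cF$. This contradicts the minimality of $d$.
\end{proof}

\begin{proposition}\label{prop:iso}
It is decidable whether $G \cong H$.
\end{proposition}

\begin{proof}
Suppose that $G \cong H$. Let $\varphi$ be a conjugacy of depth $d < \tau$, and put $\psi = \varphi|_{v_d} \in \cF$. By \eqref{eq:transport}, there are $g_v \in G$ and $h_v \in H$ such that
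\begin{equation}\label{eq:normal form}
(v\xi)^\varphi = v^\varphi\, \xi^{g_v\psi h_v} \quad\text{for all } v \in X^d.
\end{equation}
By \cref{prop:finite}~(2), we have $\psi W_\psi \subseteq G\psi$. So, after changing the elements $g_v$, we may assume that every $h_v$ has length at most $r$ over $T$. Multiplying $\varphi$ from the left by an element of $K^{X^d} \leq G$, we may further assume that every $g_v$ has length at most $|G:K|$ over $S$. Since $\varphi$ preserves the measure, $|Y|^{|v^\varphi|} \leq |X|^d$.

We can list the finitely many maps of the form \eqref{eq:normal form} with $d < \tau$ and $\psi \in \mathcal C$ that satisfy these bounds. For each of them we test whether it is a homeomorphism. If so, we use \cref{lem:effective} to test whether $S^\varphi \subseteq H$ and $T^{\varphi^{-1}} \subseteq G$. The groups are isomorphic if and only if some map passes these tests.
\end{proof}

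\begin{proposition}\label{prop:commensurable}
It is decidable whether $G$ and $H$ are abstractly commensurable.
\end{proposition}

\begin{proof}
For $\psi \in \mathcal C$, write $B = \im\psi$ as a union of $b_\psi$ cones on some layer $Y^l$. For $g \in G$, extend the homeomorphism $g^\psi$ of $B$ by the identity to $Y^\omega$. Call $\psi$ \emph{good} if there are subgroups $U \leq G$ of index at most $r\,|H:L^{Y^l}|$ and $W \leq H$ of index at most $r$ such that
\[
U^\psi \leq H, \qquad W \text{ preserves } B, \qquad \psi W\psi^{-1} \leq G.
\]
Generating sets for all subgroups of at most a given index can be listed, as images of subgroups of a free group. So goodness is decidable by \cref{lem:effective}.

Every $\psi \in \cF$ is good. Indeed, take $W = W_\psi$, and let $U$ consist of those elements of $U_\psi$ that correspond to restrictions of elements of $W_\psi \cap L^{Y^l}$ to $B$. Conversely, if $\psi$ is good, then $G^\psi \cap \rist_H(B)$ contains $U^\psi$ and $W \cap \rist_H(B)$. So $G$ is commensurable with $\rist_H(B)$, and hence with the direct power $H^{b_\psi}$.

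We claim that $G$ and $H$ are commensurable if and only if $(1,1)$ lies in the subsemigroup of
\[
\Z/(|X|-1)\Z \times \Z/(|Y|-1)\Z
\]
generated by the pairs $(1,b_\psi)$ with $\psi$ good. This condition is decidable.

If a commensuration $\varphi$ exists, its sections on a deep layer $X^n$ are good. The number of cones in any partition of $Y^\omega$ is congruent to $1$ modulo $|Y|-1$. So the pairs belonging to the sections $\varphi|_v$, for $v \in X^n$, add up to $(1,1)$. Conversely, let the pairs of good maps $\psi_1,\dots,\psi_N$ add up to $(1,1)$, and put $b = \sum_i b_{\psi_i}$. Then $G^N$ is commensurable with $H^b$. Since $G$ is commensurable with $G^{|X|}$, it is commensurable with $G^N$. Likewise $H$ is commensurable with $H^b$.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
Statements (1) and (2) are \cref{prop:out comm}. Statement (3) follows from \cref{prop:iso,prop:commensurable}.
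\end{proof}

\section{Examples}\label{sec:examples}

We relate the results to the known computations, prove \cref{cor:quadratic}, and show that boundedness cannot be dropped.

\begin{example}
Let $G$ be admissible and self-replicating, and suppose that all its automorphisms are induced by automorphisms of the tree. For $\varphi \in \Aut(G)$, every section $\varphi|_v$ normalises $G$. By \eqref{eq:transport}, its class in $\Out(G)$ depends only on $|v|$. So taking sections on the first layer defines an endomorphism $\sigma$ of $\Out(G)$. By \cref{thm:finite}, the periodic points of $\sigma$ form a finite subgroup $F$, and every element is mapped into $F$ by some power of $\sigma$. Hence
\[
\Out(G) = \Bigl(\,\bigcup_{n} \ker \sigma^n\Bigr) \rtimes F.
\]
This explains the shape of the answer in \cite{Pet22} for regular multi-GGS groups. There the first factor is an infinite elementary abelian $p$-group and $F$ is a subgroup of $\mathbb F_p^\times \times \mathbb F_p^\times$.
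\end{example}

\begin{example}
The constant GGS-groups are excluded in \cite{Pet22}. They are self-replicating and weakly regular branch over the derived subgroup of a subgroup of index $p$, see~\cite{FGU17}. So they are admissible, and $G/K$ is virtually abelian. The same is true for the Basilica group, with $K = G'$. All groups $(G/K) \wr \Sym(X^n)$ are then virtually abelian. By \cref{prop:virtually inner}, every finitely generated subgroup of $\Out(G)$ is virtually abelian.
\end{example}

\begin{example}
Let $f(z) = z^2+c$, where $0$ has exact period $n$. The \emph{kneading sequence} of $f$ is the word $\nu_1\cdots\nu_{n-1}$ in which $\nu_j = 1$ if $f^j(0)$ and $f(0)$ lie on the same side of $0$ in the Hubbard tree, and $\nu_j = 0$ otherwise. By \cite{BN08}, the group $\IMG(f)$ is generated by a bounded automaton over two letters that depends only on this word. It is infinite cyclic for $n = 1$. For $n \geq 2$ it is self-replicating and weakly regular branch over its derived subgroup, hence admissible. The loop around infinity acts as a conjugate of the binary adding machine.

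We recall the description of the Julia set $J$ of $f$ from \cite[Chapters~3 and~6]{Nek05}. Call two left-infinite words $\cdots x_2x_1$ and $\cdots y_2y_1$ equivalent if there are elements $g_j$, taken from a finite subset of $\IMG(f)$, with $(x_j\cdots x_1)^{g_j} = y_j \cdots y_1$ for all $j$. The quotient space is homeomorphic to $J$, and deleting the letter $x_1$ corresponds to applying $f$.
\end{example}

\begin{proof}[Proof of \cref{cor:quadratic}]
Suppose that $G = \IMG(f)$ and $H = \IMG(\tilde f)$ are isomorphic. We may assume that both periods are at least $2$. Let $\varphi$ be a conjugacy. The only clopen partitions invariant under the binary adding machine are those given by the layers, so $\varphi$ is an automorphism of the tree. By self-replication, its sections are conjugacies. By \eqref{eq:transport}, those on one layer lie in a single coset $\psi H$.

By \cref{thm:finite}, we may replace $\varphi$ by a section and assume that $\varphi|_u = \varphi$ for a word $u$ of length $k \geq 1$. For $i \in \Z/k\Z$, let $\Sigma_i$ be the finite set of sections of $\varphi$ at words of length congruent to $i$. It lies in a single coset $\psi H$.

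Say that $\cdots x_2x_1$ is \emph{$i$-related} to $\cdots y_2y_1$ if, for every $j$, some element of $\Sigma_{i-j}$ maps $x_j \cdots x_1$ to $y_j \cdots y_1$. This relation is closed. The condition for $j$ implies that for $j-1$, so by compactness every word occurs on either side of the relation. For $\psi,\psi' \in \Sigma_{i-j}$ we have $\psi^{-1}G\psi' = H$. Hence, given two $i$-related pairs, the first entries are equivalent for $G$ if and only if the second entries are equivalent for $H$. The relation therefore induces a homeomorphism $h_i \colon J \to \tilde J$ between the Julia sets. In functional notation,
\begin{equation}\label{eq:julia}
h_{i-1} \circ f = \tilde f \circ h_i.
\end{equation}

We use the standard structure of these Julia sets, see~\cite{DH}. The simple closed curves in $J$ are the boundaries of the bounded Fatou components. Let $C_j$ be the one that surrounds $f^j(0)$. Then $C_0$ is the only such curve on which $f$ is not injective. So \eqref{eq:julia} gives $h_i(C_0) = \tilde C_0$ for all $i$, and then $h_0(C_j) = \tilde C_j$ for all $j$. In particular, the two periods are equal, say to $n$.

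For $0<j<n$, all paths in $J$ from $C_j$ to $C_0$ first meet $C_0$ in the same point $z_j$. It is the point where the arc of the Hubbard tree from $f^j(0)$ to $0$ crosses $C_0$. Inside $C_0$ that arc follows an internal ray, so $\nu_j = 1$ if and only if $z_j = z_1$. This condition is preserved by $h_0$. Hence the kneading sequences agree. The converse is the result of~\cite{BN08} recalled above.
\end{proof}

\begin{example}
Let $n \geq 1$. We construct a finitely generated, contracting, self-replicating regular branch group $G$ with $\GL_n(\Z) \leq \Out(G)$.

Let $A = \Alt(5)$ act on the lattice $\Lambda$ of vectors in $\Z^5$ with coordinate sum zero. Put $N = \Lambda \oplus (\Lambda \otimes \Z^n)$ and $P = N \rtimes A$. Then $P$ is the normal closure of $A$. Choose a set $X$ of representatives for $N/3N$ that contains $0$ and the twenty roots $e_i - e_j$ of the first summand. Expansion in base $3$ identifies $N \otimes \Z_3$ with $X^\omega$. The affine action of $P$ is then closed under taking sections, spherically transitive and self-replicating. It is contracting because $A$ acts by Euclidean isometries.

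Fix a root $y \in X$. For $a \in A$, let $\beta(a)$ be the automorphism that fixes the first layer and has the section $\beta(a)$ at $0$, the section $a$ at $y$, and trivial sections at all other letters. Put $G = \langle P, \beta(A) \rangle$.

Choose $a_0 \in A$ that moves $y$, and let $t \in P$ be the map $z \mapsto (z-y)^{a_0} + y$. It fixes the vertex $y$ with section $a_0$, and moves the vertex $0$. Therefore
\[
[\beta(a), \beta(a')^t] = y * [a, a'^{\,a_0}].
\]
As $A$ is perfect, $G$ contains $y*A$, and hence $y*P$ and $0*\beta(A)$. Conjugating by translations gives $G^X \leq G$. So $G$ is regular branch.

The group $B = \langle A, \beta(A) \rangle$ is finite; it is the wreath product of $A$ with $A$ acting on the roots. Each $b \in B$ fixes the vertex $0$ with section $b$, and its other sections on the first layer lie in $P$. An element $p \in P \smallsetminus A$ moves the origin. So, in a deep section of a product $bpb'$ with $b,b' \in B$, at least one of $b$ and $b'$ contributes an element of $P$. By induction on the number of factors from $B$, all sections of a given $g \in G$ on some layer lie in $PBP$. Hence all deep sections of $g$ lie in the finite set $\mathcal N B^* \mathcal N$, where $\mathcal N$ is a finite set witnessing that $P$ is contracting and $B^*$ is the set of all sections of elements of $B$. Thus $G$ is contracting.

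The group $\GL_n(\Z)$ acts linearly on $N \otimes \Z_3$ through the factor $\Z^n$. It normalises $P$, centralises $A$ and fixes $y$, so it centralises $\beta(A)$. Hence it normalises $G$. Every element of $G$ acts on some cone as an affine map with linear part in $A$, so $G \cap \GL_n(\Z) = 1$. Since $G$ has trivial centraliser in $\Homeo(X^\omega)$, the group $\GL_n(\Z)$ embeds in $\Out(G)$.
\end{example}

\end{document}
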